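\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\title[Unirationality of conic bundles over $\mathbb{F}_q$]
{Unirationality and rational curves on conic bundles over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
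\subjclass[2020]{14G15, 14M20, 14M22, 14J26, 11T06, 12G05}
\keywords{Conic bundles, unirationality, $R$-equivalence, finite fields}

\begin{document}

\begin{abstract}
We prove that every conic bundle surface over the projective line over a finite field is unirational, and that any two of its rational points lie on a rational curve.
This answers a question of Yanchevski\u{\i}, with no restriction on the field or on the singular fibers.
The same conclusions hold for fibrations in flag varieties and in torsors under connected reductive groups.
We also show that del Pezzo fibrations of degree at least $4$ over the projective line are unirational in odd characteristic.
The main tool is a field of dimension at most one which is an increasing union of rational function fields over $\F_q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rationally connected variety with a rational point is expected to contain many rational curves defined over its ground field.
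Over local fields, such curves can be produced by deformation theory.
Over a small finite field this method is not available, because a parameter space of curves may be smooth and geometrically irreducible and still have no useful rational point.

Let $X$ be a smooth projective separably rationally connected variety over $\F_q$.
Esnault \cite{Esn03} showed that $X(\F_q)$ is not empty.
Koll\'ar and Szab\'o \cite{KS03} showed that any two rational points of $X$ lie on a rational curve defined over $\F_q$, provided that $q$ is large in terms of the dimension and the degree of $X$.
Whether the condition on $q$ can be removed is a question of Koll\'ar, see \cite{Kol08}.
Whether $X$ is unirational over $\F_q$ is open already in dimension $2$.
In that dimension, the Minimal Model Program (MMP) leaves two classes to consider, namely del Pezzo surfaces and conic bundles.
By a \emph{conic bundle surface} we mean a smooth projective surface with a morphism to $\PP^1$ whose generic fiber is a smooth conic.
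The unirationality problem for these surfaces goes back to Iskovskikh \cite{Isk67}.
Over finite fields it was raised by Yanchevski\u{\i}, cf.\ \cite{Bou24}:

\begin{question}
Is every conic bundle surface over a finite field $k$ unirational over $k$?
\end{question}

Several partial results are known.
Conic bundle surfaces with a rational point are unirational over the real numbers \cite{Isk67} and over non-archimedean local fields \cite{Yan85}.
Over any field of characteristic different from $2$, Koll\'ar and Mella \cite{KM17} proved the same when there are at most $7$ geometric singular fibers.
Mestre treated finite fields that are large with respect to the number of singular fibers (see \cite{Mes96} and the discussion in \cite{Bou24}).
The closest result to ours is due to Boughattas \cite{Bou24}, who obtained unirationality and the triviality of $R$-equivalence when the non-split fibers lie over rational points of $\PP^1$.

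We answer the question in full.

\begin{theorem}[Surface case of Theorem \ref{thm:intro-hom}]\label{thm:intro-conic}
Let $X$ be a conic bundle surface over a finite field $k$.
Then $X$ is separably unirational over $k$.
Moreover, for all $x,x'\in X(k)$ there is a non-constant $k$-morphism $\PP^1\to X$ with $0\mapsto x$ and $\infty\mapsto x'$.
\end{theorem}

Together with the known results on del Pezzo surfaces, this leaves a single class of geometrically rational surfaces undecided.

\begin{corollary}\label{cor:intro-surfaces}
Let $X$ be a smooth projective geometrically rational surface over a finite field $k$.
If $X$ is not $k$-birational to a del Pezzo surface of degree $1$ and Picard rank $1$, then $X$ is unirational over $k$.
\end{corollary}

Our method does not reach the excluded surfaces, and it does not answer Koll\'ar's question for arbitrary separably rationally connected varieties.

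\subsection{Higher dimensional case}

The proof uses little about conics.
Call a variety \emph{homogeneous} if it is a flag variety or a torsor under a connected reductive group (Definition \ref{def:hom}).
Examples are smooth quadrics of positive dimension, Severi--Brauer varieties, and the varieties defined by norm equations for separable extensions.

\begin{theorem}\label{thm:intro-hom}
Let $X$ be a proper variety of positive dimension over a finite field $k$.
\begin{enumerate}
\item If $k(X)$ is the function field of a homogeneous variety over $k(t)$, then $X$ is separably unirational over $k$.
\item Suppose that there are fields $k=F_0\subset F_1\subset\dots\subset F_l=k(X)$ such that each $F_{j+1}$ is the function field of a homogeneous variety over $F_j$.
Let $x,x'\in X(k)$ be smooth points.
Then there is a non-constant $k$-morphism $\PP^1\to X$ with $0\mapsto x$ and $\infty\mapsto x'$, whose image meets any given dense open subset of $X$.
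\end{enumerate}
\end{theorem}

Part (2) applies to the varieties in (1), and also to conic bundles, quadric bundles and Severi--Brauer bundles over $\PP^n$ for every $n$.
For these varieties it removes the condition on $q$ from the statement of Koll\'ar and Szab\'o recalled above.

Using a theorem of Tian \cite{Tia25}, we also treat a class of three-dimensional Mori fiber spaces whose fibers are not homogeneous.

\begin{theorem}\label{thm:intro-dP}
Let $X$ be a smooth projective $3$-fold over a finite field $k$, and let $X\to\PP^1$ be a morphism whose generic fiber is a smooth del Pezzo surface of degree $d\geq 4$.
If $d=4$, assume that $k$ has odd characteristic.
Then $X$ is unirational over $k$.
\end{theorem}

Let us outline the proof of Theorem \ref{thm:intro-conic}.
The generic fiber of $X$ defines a class in $\Br(k(t))$, and we look for a substitution $t=\varphi(s)$ that kills it.
By class field theory, it suffices that $\varphi$ has even local degree at every point lying over the discriminant.
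A random polynomial of large degree rarely has this property, and for a fixed $k$ the Chebotarev density theorem does not provide one.
We construct $\varphi$ explicitly.

\begin{theorem}\label{thm:intro-poly}
Let $k$ be a finite field, let $S\subset \kb^{\,*}$ be a finite set and let $n\geq 1$.
Then there is a non-constant $\varphi\in k[t]$ with $\varphi(0)=0$ such that, for every $b\in S$, the polynomial $\varphi-b$ has no multiple root and all its irreducible factors over $k(b)$ have degree divisible by $n$.
\end{theorem}

Suppose that $n=2$ and that the characteristic is odd.
The polynomial $t^2$ works exactly when every $b\in S$ is a non-square in $k(b)$.
One would therefore like to multiply each $b$ by a suitable element of $k(b)$, using only a substitution defined over $k$.
To do so, choose a field $\F_Q$ containing $S$ and let $m$ be the odd part of $Q-1$.
The $m$-th roots of $b$ are eigenvectors of the Frobenius map $\tau(y)=y^Q$, and they share an eigenvalue $\beta$.
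For $g\in k[X]$, the additive polynomial $g(\tau)$ multiplies all of them by $g(\beta)$.
After a preliminary substitution the eigenvalues attached to distinct points are distinct, so these multipliers can be prescribed by the Chinese remainder theorem.
We also arrange that the roots of $g$ have even order, which forces the additional preimages created by the kernel of $g(\tau)$ to have even degree.
The link between the orders of the roots of $g$ and the degrees of the roots of $g(\tau)$ is due to Ore \cite{Ore34}.
Power substitutions were used to control factorizations over a fixed finite field by Hall \cite{Hal06} and Pollack \cite{Pol08}.

Iterating Theorem \ref{thm:intro-poly}, we obtain an increasing union $\Omega$ of rational function fields $k(s_i)$ such that every finite extension of $\Omega$ has trivial Brauer group (Section \ref{sect:poly}).
An $\Omega$-point of a proper $k$-variety is given by a $k$-morphism from $\PP^1$, and every homogeneous variety over $\Omega$ has a point.
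Thus rational curves can be lifted from the base of a fibration to its total space, in the same way as rational points over a finite field.
This is done in Section \ref{sect:hom}.
In Section \ref{sect:dP} we show that the same substitutions remove the Brauer--Manin obstruction on the generic fiber of a del Pezzo fibration.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The letter $k$ denotes a finite field of characteristic $p$ and cardinality $q$, and $\kb$ is an algebraic closure. The letter $Q$ denotes a power of $q$, and $\F_Q\subset\kb$ is the field with $Q$ elements.
\item The \emph{order} of an element of $\kb^{\,*}$ is its multiplicative order.
\item A \emph{variety} is a geometrically integral separated scheme of finite type over a field. A variety $X$ over $K$ is \emph{(separably) unirational} if there is a dominant (separable) rational map $\PP^N_K\dashrightarrow X$ for some $N$.
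\item Let $L/K$ be a finite separable extension of global fields and let $w$ be a place of $L$ over a place $v$ of $K$. The \emph{local degree} at $w$ is $[L_w:K_v]$. It is the product of the ramification index and the residue degree.
\item If $E$ is a henselian non-trivially valued field and $Y$ is an $E$-variety, we give $Y(E)$ the valuation topology. \'Etale morphisms induce local homeomorphisms, see \cite[\S 3.1]{GGMB14}. Hence smooth morphisms induce open maps. Moreover, if $Y$ is smooth and $U\subset Y$ is a dense open subvariety, then $U(E)$ is open and dense in $Y(E)$.
\end{enumerate}

\subsection{Homogeneous varieties over fields of dimension at most one}

\begin{definition}\label{def:hom}
Let $K$ be a field.
A \emph{flag variety} over $K$ is the variety of parabolic subgroups of a given Galois-stable type in a connected reductive $K$-group.
A $K$-variety is \emph{homogeneous} if it is a flag variety or a torsor under a connected reductive $K$-group.
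\end{definition}

A field $E$ has \emph{dimension at most one} if $\Br(E')=0$ for every finite separable extension $E'/E$.
The same then holds for every algebraic extension of $E$, see \cite[II.3.1]{Ser97}.
Over such a field, $H^1(E,G)$ is trivial for every connected reductive group $G$.
This is a theorem of Steinberg \cite[Theorem 1.9]{Ste65}, extended to imperfect fields by Borel and Springer \cite[8.6]{BS68}.

\begin{lemma}\label{lem:hom}
Let $Y$ be a homogeneous variety over a field $E$ of dimension at most one.
Then $Y$ is $E$-birational to $T\times\A^m$ for some $E$-torus $T$ and some $m\geq 0$.
\end{lemma}

\begin{proof}
Let $G$ be the group in Definition \ref{def:hom}.
It is an inner twist of a quasi-split group, and torsors under the adjoint group of the latter are trivial.
Hence $G$ has a Borel subgroup $B$ defined over $E$.
Recall that the unipotent radical of a parabolic $E$-subgroup is isomorphic to an affine space as an $E$-variety \cite[3.18]{BT65}.

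If $Y$ is a torsor, then $Y\simeq G$.
The big cell of $G$ is the product of a maximal torus of $B$ and of two such unipotent radicals.

If $Y$ is a flag variety, there is a unique parabolic subgroup $P\supset B$ of the given type.
By uniqueness it is defined over $E$, so $Y\simeq G/P$.
The open cell of $G/P$ is isomorphic to the unipotent radical of an opposite parabolic subgroup.
\end{proof}

For every torus $T$ over a field $K$, there is an exact sequence of $K$-tori
\begin{equation}\label{eq:torus}
1\longrightarrow T'\longrightarrow R\longrightarrow T\longrightarrow 1
\end{equation}
in which $R$ is a product of Weil restrictions of $\Gm$ along finite separable extensions.
To obtain it, write the cocharacter lattice of $T$ as a quotient of a free module over the group ring of a finite Galois extension splitting $T$.
The variety $R$ is an open subset of an affine space, and $R\to T$ is smooth.

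\subsection{Elements of order divisible by a prime}

In this subsection, $r$ is a prime different from $p$.

\begin{lemma}\label{lem:roots}
Suppose that $r\mid Q-1$ and $r\nmid N$.
Then every element of $\F_{Q^N}^*$ whose order is a power of $r$ lies in $\F_Q$.
\end{lemma}

\begin{proof}
The index of $\F_Q^*$ in $\F_{Q^N}^*$ is $1+Q+\dots+Q^{N-1}$, which is congruent to $N$ modulo $r$.
\end{proof}

\begin{lemma}\label{lem:interpolation}
Let $f\in k[X]$ be squarefree with $f(0)\neq0$, and let $c$ be a unit of $k[X]/(f)$.
Then there is a non-zero $g\in k[X]$ with $g\equiv c \pmod f$ such that every root of $g$ is non-zero and has order divisible by $r$.
\end{lemma}

\begin{proof}
Let $k'=k(\mu_r)$ and choose $\gamma\in k'^*$ which is not an $r$-th power.
The ring $k[X]/(f)$ is a product of finite fields, and $k'[X]/(f)$ is finite \'etale over it.
So the norm is surjective on units, and $c$ is the norm of a unit $c'$ of $k'[X]/(f)$.

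Every invertible residue class modulo $Xf$ in $k'[X]$ contains monic irreducible polynomials of all sufficiently large degrees \cite[Theorem 4.8]{Ros02}.
Choose a monic irreducible $g_1\in k'[X]$ of even degree with $g_1\equiv c'\pmod f$ and $g_1(0)=\gamma$.
A root $\rho$ of $g_1$ has norm $\gamma$ over $k'$, so it is not an $r$-th power in $k'(\rho)$.
Therefore $r$ divides the order of $\rho$.
Let $g$ be the product of the conjugates of $g_1$ under $\Gal(k'/k)$.
Then $g\equiv c\pmod f$, and every root of $g$ is conjugate to $\rho$ over $k$.
\end{proof}

\section{Polynomials with prescribed residue degrees}\label{sect:poly}

In this section we prove Theorem \ref{thm:intro-poly} and construct the field $\Omega$.
From now on, $S$ denotes a non-empty finite subset of $\kb^{\,*}$ that is stable under $\Gal(\kb/k)$.
Every finite subset of $\kb^{\,*}$ is contained in such a set.

\begin{definition}
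A non-constant polynomial $\varphi\in k[t]$ is \emph{admissible for $S$} if $\varphi(0)=0$ and $\varphi-b$ has no multiple root for any $b\in S$.
It is \emph{$n$-inert over $S$} if it is admissible for $S$ and $n$ divides $[k(x):k(\varphi(x))]$ for every $x\in\varphi^{-1}(S)$.
\end{definition}

\begin{remark}\label{rmk:composition}
If $\varphi_1$ is admissible for $S$, then $S_1=\varphi_1^{-1}(S)$ is again a non-empty finite Galois-stable subset of $\kb^{\,*}$.
If $\varphi_1$ is $n_1$-inert over $S$ and $\varphi_2$ is $n_2$-inert over $S_1$, then $\varphi_1\circ\varphi_2$ is $n_1n_2$-inert over $S$.
\end{remark}

We first deal with the prime $p$.

\begin{lemma}\label{lem:AS}
Suppose that $S\subset\F_Q$ and let $\varphi=t^Q-t$.
Then $\varphi^{-1}(S)\subset\F_{Q^p}\setminus\F_Q$, and $\varphi$ is $p$-inert over $S$.
\end{lemma}

\begin{proof}
We have $\varphi(0)=0$ and $\varphi'=-1$, so $\varphi$ is admissible.
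If $x^Q=x+b$ with $b\in S$, then $x^{Q^i}=x+ib$ for all $i$.
As $b\neq0$, this gives $[\F_Q(x):\F_Q]=p$.
Since $k(b)\subset\F_Q$, this degree divides $[k(x):k(b)]$.
\end{proof}

\subsection{Primes different from the characteristic}

Fix a prime $r\neq p$.
We say that $S$ is \emph{separated} if there are no distinct $b,b'\in S$ such that the order of $b'/b$ is a power of $r$.

\begin{lemma}\label{lem:separation}
There is a polynomial $\varphi$, admissible for $S$, such that $\varphi^{-1}(S)$ is separated.
\end{lemma}

\begin{proof}
{\bf Step 1:} We reduce to the case where, for every $b\in S$, the element $b+1$ is non-zero and its order is not a power of $r$.

Choose $Q_0$ with $S\subset\F_{Q_0}$ and $r\mid Q_0-1$.
By Remark \ref{rmk:composition}, we may replace $S$ by its preimage under $t^{Q_0}-t$.
Then $b+1\in\F_{Q_0^p}\setminus\F_{Q_0}$ for all $b\in S$ by Lemma \ref{lem:AS}, and Lemma \ref{lem:roots} gives the claim.

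{\bf Step 2:} We construct $\varphi$.

Choose $Q$ with $S\subset\F_Q$ and $r\mid Q-1$, and write $Q-1=r^vm$ with $r\nmid m$.
Set
\[
\varphi(t)=(t+1)^m-1.
\]
This polynomial is admissible, because $p\nmid m$ and $-1\notin S$.

Let $u\in\varphi^{-1}(S)$ and $b=\varphi(u)$, and put $\beta=(b+1)^{r^v}\in\F_Q$.
Then $\beta^m=1$, and $\beta\neq1$ by Step 1.
From $(u+1)^m=b+1$ we get $(u+1)^Q=\beta(u+1)$.
Hence $u\in\F_{Q^m}\setminus\F_Q$ and
\begin{equation}\label{eq:affine}
u^Q=\beta u+(\beta-1).
\end{equation}

Suppose that $u'=\zeta u$ also lies in $\varphi^{-1}(S)$, where the order of $\zeta$ is a power of $r$.
Let $\beta'$ be attached to $u'$ as above.
Since $u,u'\in\F_{Q^m}$, Lemma \ref{lem:roots} shows that $\zeta\in\F_Q$.
Comparing \eqref{eq:affine} for $u$ and for $u'$, we find
\[
\zeta\beta u+\zeta(\beta-1)=\beta'\zeta u+(\beta'-1).
\]
The elements $1$ and $u$ are linearly independent over $\F_Q$.
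Thus $\beta=\beta'$ and $\zeta(\beta-1)=\beta-1$, so that $\zeta=1$.
\end{proof}

The next proposition is the core of the article.

\begin{proposition}\label{prop:inert}
Suppose that $S$ is separated and that $r$ divides $|k(b)^*|$ for every $b\in S$.
Then there is a polynomial which is $r$-inert over $S$.
\end{proposition}

\begin{proof}
Choose $Q$ with $S\subset\F_Q$, and write $Q-1=r^vm$ with $r\nmid m$.
Let $\tau\colon\kb\to\kb$ be the map $y\mapsto y^Q$.

{\bf Step 1:} We construct the polynomial.

For $b\in S$, put $\beta_b=b^{r^v}$.
The map $b\mapsto\beta_b$ is Galois-equivariant, and it is injective because $S$ is separated.
Hence $k(\beta_b)=k(b)$.
The polynomial $f=\prod_{b\in S}(X-\beta_b)$ lies in $k[X]$, is squarefree and does not vanish at $0$.
Evaluation at the $\beta_b$ identifies $k[X]/(f)$ with the product of the fields $k(b)$, where $b$ runs through representatives of the Galois orbits in $S$.

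For each representative $b$, choose $c_b\in k(b)^*$ such that
\begin{equation}\label{eq:nonpower}
b\,c_b^{-m}\ \text{ is not an $r$-th power in } k(b).
\end{equation}
This is possible since $k(b)^*/k(b)^{*r}$ has order $r$ and $r\nmid m$.
Define $c_b$ on the rest of $S$ by conjugation, so that \eqref{eq:nonpower} holds for all $b\in S$.
By Lemma \ref{lem:interpolation}, there is $g=\sum g_iX^i\in k[X]$ with $g(\beta_b)=c_b$ for all $b\in S$, all of whose roots are non-zero and of order divisible by $r$.
Set
\[
L(y)=\sum_i g_i\,y^{Q^i},\qquad \varphi(t)=L(t^r)^m .
\]
As a map from $\kb$ to itself, $L$ equals $g(\tau)$ and is $\F_Q$-linear.
We have $\varphi(0)=0$ and
\[
\varphi'(t)=m\,r\,g_0\,t^{r-1}L(t^r)^{m-1}.
\]
As $mrg_0\neq0$ in $k$, the derivative does not vanish at any point where $\varphi$ is non-zero.
So $\varphi$ is admissible for $S$.

{\bf Step 2:} We show that $\varphi$ is $r$-inert over $S$.

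Let $x\in\kb$ with $\varphi(x)=b\in S$, and assume that $N=[k(x):k(b)]$ is prime to $r$.
Put $y=x^r$ and $w=L(y)$.
Then $w^m=b$, and so $w^{Q-1}=b^{r^v}$.
In other words, $\tau(w)=\beta_bw$.
Since $\beta_b$ is fixed by $\tau$, it follows that
\[
L(w)=g(\beta_b)\,w=c_b\,w.
\]
As $c_b\in\F_Q$, the element $z=y-w/c_b$ satisfies $g(\tau)(z)=0$.

On the other hand, $z$ lies in $k(x)$, which is contained in $\F_{Q^N}$ because $k(b)\subset\F_Q$.
Thus $(\tau^N-1)(z)=0$.
The roots of $g$ have order divisible by $r$, so $g$ and $X^N-1$ are coprime in $k[X]$.
Therefore $z=0$, and
\[
b\,c_b^{-m}=(w/c_b)^m=y^m=(x^m)^r.
\]
Taking the norm from $k(x)$ to $k(b)$, we see that $(b\,c_b^{-m})^N$ is an $r$-th power in $k(b)$.
Since $r\nmid N$, this contradicts \eqref{eq:nonpower}.
\end{proof}

\begin{example}
Take $k=\F_3$, $S=\{1\}$ and $r=2$.
We may choose $Q=3$, $m=1$, $c_1=-1$ and $g=X+1$.
Then $\varphi=t^6+t^2$, and $\varphi-1=(t^2+1)(t^4-t^2-1)$ has only irreducible factors of even degree.
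\end{example}

\begin{proof}[Proof of Theorem \ref{thm:intro-poly}]
We show by induction on $n$ that every $S$ admits an $n$-inert polynomial.
For $n=1$ we take $\varphi=t$.
By Remark \ref{rmk:composition} and Lemma \ref{lem:AS}, it remains to treat the case where $n=r$ is a prime different from $p$.

By induction, there is a polynomial $\varphi_1$ which is $(r-1)$-inert over $S$.
Every $b\in S_1=\varphi_1^{-1}(S)$ has degree over $k$ divisible by $r-1$, so $r$ divides $|k(b)^*|$.
By Lemma \ref{lem:separation}, there is $\varphi_2$, admissible for $S_1$, such that $S_2=\varphi_2^{-1}(S_1)$ is separated.
For $b\in S_2$ we have $k(b)\supset k(\varphi_2(b))$, so $r$ still divides $|k(b)^*|$.
By Proposition \ref{prop:inert}, there is a polynomial $\varphi_3$ which is $r$-inert over $S_2$.
Then $\varphi_1\circ\varphi_2\circ\varphi_3$ is $r$-inert over $S$.
\end{proof}

\begin{remark}
For $n>1$, some rational point has to be left out of $S$ in Theorem \ref{thm:intro-poly}.
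Indeed, $\varphi-\varphi(0)$ has a linear factor for every non-constant $\varphi\in k[t]$.
\end{remark}

\subsection{A union of rational function fields of dimension at most one}

Allowing ramification, we can treat an arbitrary finite set of places.

\begin{corollary}\label{cor:local-degrees}
Let $\Sigma$ be a finite set of places of $k(t)$ and let $n\geq1$.
There is $\varphi\in k[s]$ with $\varphi(0)=0$ and $\varphi'\neq0$ such that the extension $k(s)/k(t)$ given by $t=\varphi(s)$ has local degree divisible by $n$ at every place over $\Sigma$.
\end{corollary}

\begin{proof}
We may assume that $n\geq2$.
Let $\theta(u)=u^n+u^{n+1}+u^{2n}$.
Then $\theta'\neq0$, and the ramification indices of $\theta$ at $0$ and $\infty$ are $n$ and $2n$.
Choose $S$ containing all the points of $\kb^{\,*}$ that $\theta$ maps into $\Sigma$.
Let $\psi$ be $n$-inert over $S$, and set $\varphi=\theta\circ\psi$.
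The image under $\psi$ of a place of $k(s)$ over $\Sigma$ is either in $S$ or in $\{0,\infty\}$.
In the first case $n$ divides the residue degree of the place, and in the second case $n$ divides its ramification index.
\end{proof}

\begin{theorem}\label{thm:tower}
There are polynomials $\varphi_i\in k[s]$ for $i\geq1$, with $\varphi_i(0)=0$, $\varphi_i'\neq0$ and $i!\mid\deg\varphi_i$, that have the following property.
Let $K_i=k(s_i)$, and embed $K_{i-1}$ in $K_i$ by $s_{i-1}=\varphi_i(s_i)$.
Then the three fields
\[
\Omega=\bigcup_i K_i,\qquad E_0=\bigcup_i k((s_i)),\qquad E_\infty=\bigcup_i k((1/s_i))
\]
have dimension at most one.
\end{theorem}

\begin{proof}
Enumerate the places of $K_0$ as $v_1,v_2,\dots$.
Using Corollary \ref{cor:local-degrees}, choose $\varphi_i$ inductively so that $K_i/K_{i-1}$ has local degree divisible by $i!$ at every place lying over one of $v_1,\dots,v_i$.
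Summing the local degrees over a single place of $K_{i-1}$, we get $i!\mid\deg\varphi_i$.
Each $\varphi_i$ fixes $0$ and $\infty$, so the completions at these places form increasing sequences, and $E_0$ and $E_\infty$ are well defined.

Let $\Omega'/\Omega$ be a finite separable extension and let $\alpha\in\Br(\Omega')$.
For some $i$, there is a finite separable extension $K'/K_i$ contained in $\Omega'$ such that $\alpha$ comes from a class $\alpha'\in\Br(K')$.
Let $n$ be the order of $\alpha'$ and let $d=[K':K_i]$.
The class $\alpha'$ has non-zero local invariant only at a finite set $\Sigma'$ of places of $K'$.
Choose $j>i$ such that $n\cdot d!$ divides $j!$ and every place in $\Sigma'$ lies over one of $v_1,\dots,v_j$.

Let $w$ be a place of $K'K_j$ over $\Sigma'$.
Its local degree over $K_i$ is divisible by $j!$.
The local degrees of $K'/K_i$ are at most $d$, so they divide $d!$.
Hence the local degree of $w$ over $K'$ is divisible by $n$.
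Restriction multiplies local invariants by local degrees.
Therefore all the local invariants of $\alpha'$ over $K'K_j$ vanish.
By the Albert--Brauer--Hasse--Noether theorem, $\alpha'$ vanishes in $\Br(K'K_j)$, and so $\alpha=0$.

For $E_0$ and $E_\infty$ the argument is the same, with the Brauer group of a local field in place of that of a global field.
Indeed, for fixed $i$ and large $j$, the degrees $[k((s_j)):k((s_i))]$ and $[k((1/s_j)):k((1/s_i))]$ are divisible by $j!$.
\end{proof}

\section{Rational curves on fibrations in homogeneous varieties}\label{sect:hom}

In this section we fix fields $K_i$, $\Omega$, $E_0$ and $E_\infty$ as in Theorem \ref{thm:tower}, and we prove Theorem \ref{thm:intro-hom} and its consequences.

\subsection{Unirationality}

\begin{proof}[Proof of Theorem \ref{thm:intro-hom}(1)]
Identify $k(t)$ with $K_0$, and write $k(X)=K_0(Y)$ with $Y$ homogeneous.
By Lemma \ref{lem:hom}, $Y_\Omega$ is birational to $T\times\A^m$ for an $\Omega$-torus $T$.
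The sequence \eqref{eq:torus} then gives a dominant separable rational map $\A^N_\Omega\dashrightarrow Y_\Omega$.
This map is defined over some $K_i$.
We obtain separable extensions
\[
k(X)=K_0(Y)\subset K_i(Y)\subset K_i(y_1,\dots,y_N)=k(s_i,y_1,\dots,y_N),
\]
and the last field is purely transcendental over $k$.
\end{proof}

\subsection{Rational curves through two points}

The fields $E_0$ and $E_\infty$ are algebraic over local fields, hence henselian.
The field $\Omega$ is dense in $E_0\times E_\infty$, because $K_i$ is dense in $k((s_i))\times k((1/s_i))$ for every $i$.

\begin{definition}
A smooth $\Omega$-variety $Y$ has the \emph{approximation property} if $Y(\Omega)$ is non-empty and dense in $Y(E_0)\times Y(E_\infty)$.
\end{definition}

If $U\subset Y$ is a dense open subvariety, then $U(E_0)\times U(E_\infty)$ is open and dense in $Y(E_0)\times Y(E_\infty)$.
So the approximation property is a birational invariant of smooth $\Omega$-varieties.
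It holds for affine spaces, and it is stable under products.

\begin{lemma}\label{lem:approx-hom}
Every homogeneous variety over $\Omega$ has the approximation property.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:hom}, it suffices to treat a torus $T$.
Consider the sequence \eqref{eq:torus}.
The variety $R$ is rational, so it has the approximation property.
Since $E_0$ and $E_\infty$ have dimension at most one, we have $H^1(E_0,T')=H^1(E_\infty,T')=0$.
Hence the continuous map
\[
R(E_0)\times R(E_\infty)\longrightarrow T(E_0)\times T(E_\infty)
\]
is surjective, and the image of $R(\Omega)$ is dense.
\end{proof}

We now apply the classical fibration method over the field $\Omega$.

\begin{proposition}\label{prop:approx}
Let $k=F_0\subset\dots\subset F_l$ be fields such that each $F_{j+1}$ is the function field of a homogeneous variety over $F_j$.
If $V$ is a smooth $k$-variety with function field $F_l$, then $V_\Omega$ has the approximation property.
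\end{proposition}

\begin{proof}
We argue by induction on $l$, the case $l=0$ being trivial.
Write $F_l=F_{l-1}(Y)$ with $Y$ homogeneous.
Spread out the reductive group together with the torsor or the flag variety.
This gives a smooth $k$-variety $Z$ with function field $F_{l-1}$ and a smooth morphism $\pi\colon\mathcal{Y}\to Z$ with generic fiber $Y$, all of whose fibers are homogeneous varieties.
By birational invariance, we may assume that $V=\mathcal{Y}$.

By induction, $Z_\Omega$ has the approximation property.
By Lemma \ref{lem:approx-hom}, so does the fiber $\mathcal{Y}_z$ for every $z\in Z(\Omega)$.
In particular, $\mathcal{Y}(\Omega)\neq\emptyset$.
Let $W\subset\mathcal{Y}(E_0)\times\mathcal{Y}(E_\infty)$ be open and non-empty.
As $\pi$ is smooth, $\pi(W)$ is open, so it contains a point $z\in Z(\Omega)$.
Then $W$ meets $\mathcal{Y}_z(E_0)\times\mathcal{Y}_z(E_\infty)$ in a non-empty open set, which contains a point of $\mathcal{Y}_z(\Omega)$.
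\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-hom}(2)]
Let $V$ be the smooth locus of $X$, and let $U\subset V$ be a dense open subvariety.
Since $\dim X>0$, we may shrink $U$ and assume that $x\notin U$.

Embed an affine neighborhood of $x$ in $V$ into an affine space over $k$, with $x$ at the origin.
Let $W_0\subset V(E_0)$ be the set of points of this neighborhood all of whose coordinates have positive valuation.
It is open, and it contains $x$.
Define $W_\infty\subset V(E_\infty)$ in the same way from $x'$.
The set $(W_0\cap U(E_0))\times(W_\infty\cap U(E_\infty))$ is open and non-empty.
By Proposition \ref{prop:approx}, it contains a point $P\in U(\Omega)$.

The point $P$ is defined over some $K_i=k(s_i)$.
As $X$ is proper, it extends to a $k$-morphism $h\colon\PP^1\to X$, where $s_i$ is the coordinate on $\PP^1$.
The conditions $P\in W_0$ and $P\in W_\infty$ say that $h(0)=x$ and $h(\infty)=x'$.
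The image of $h$ meets $U$ and contains $x\notin U$, so $h$ is not constant.
\end{proof}

\subsection{Surfaces and local fields}

\begin{proof}[Proof of Theorem \ref{thm:intro-conic}]
Both $\PP^1_k$ and a smooth conic over $k(t)$ are flag varieties.
Thus both parts of Theorem \ref{thm:intro-hom} apply.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro-surfaces}]
Run a $K_X$-MMP over $k$.
By \cite[Theorem 1]{Isk79}, it ends either with a del Pezzo surface of Picard rank $1$, or with a surface fibered over a smooth curve of genus $0$ whose generic fiber is a smooth conic.
In the second case the base is $\PP^1_k$, since $k$ is finite, and Theorem \ref{thm:intro-conic} applies.
In the first case the degree is at least $2$ by hypothesis.
Every del Pezzo surface of degree at least $2$ over a finite field is unirational.
For degree $2$ this is proved in \cite{STVA14,FvL16}, and the introductions of these papers give the references for degree at least $3$.
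\end{proof}

\begin{corollary}\label{cor:local}
Let $K$ be a non-archimedean local field, and let $\mathcal{X}$ be a smooth projective scheme over its ring of integers.
Suppose that the special fiber satisfies the hypothesis of Theorem \ref{thm:intro-hom}(1).
Then all the points of $\mathcal{X}(K)$ are $R$-equivalent.
\end{corollary}

\begin{proof}
The special fiber is separably unirational, hence separably rationally connected.
Under this condition, specialization induces a bijection on $R$-equivalence classes \cite[Theorem 2]{Kol04}.
We conclude by Theorem \ref{thm:intro-hom}(2).
\end{proof}

\section{Del Pezzo fibrations}\label{sect:dP}

A del Pezzo surface of degree at most $4$ over a field of dimension one need not have a rational point \cite{CTM04}.
So in this section we stop at a finite level of the tower and use the arithmetic of global fields.
For a smooth projective variety $Y$ over a global field $L$, we write $Y(\mathbf{A}_L)^{\Br}$ for the set of adelic points orthogonal to $\Br(Y)$ under the Brauer--Manin pairing $\langle\,,\rangle$.
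We refer to \cite{CTS21} for the facts on Brauer groups used below.

\begin{proposition}\label{prop:BM}
Let $X$ be a smooth projective $3$-fold over $k$, and let $f\colon X\to\PP^1$ be a morphism whose generic fiber $Y$ is a smooth del Pezzo surface over $k(t)$.
Then there is a finite separable extension $L/k(t)$ such that $L$ is a rational function field over $k$ and $Y_L(\mathbf{A}_L)^{\Br}\neq\emptyset$.
\end{proposition}

\begin{proof}
A del Pezzo surface over a $C_1$-field has a rational point \cite[Theorem IV.6.8]{Kol96}.
Hence $Y$ has a point over $\kb(t)$, and therefore over $k_n(t)$ for some $n$, where $k_n/k$ is the extension of degree $n$.
It follows that $X$ is geometrically rationally chain connected, so $X(k)\neq\emptyset$ by \cite[Corollary 1.3]{Esn03}.

{\bf Step 1:} We find a rational extension $k(u)/k(t)$ such that $Y$ has local points at $u=0$ and $u=\infty$.

Let $U\subset X$ be the dense open subvariety where $f$ is smooth.
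Since $X$ is smooth and has a $k$-point, $U$ has points over $k((u))$ and over $k((1/u))$.
The images of these two sets of points under $f$ are non-empty open subsets of $\PP^1(k((u)))$ and $\PP^1(k((1/u)))$.
The subfield $k((u^p))$ is closed and nowhere dense in $k((u))$.
So, by weak approximation, there is $\psi\in k(u)\setminus k(u^p)$ lying in both open subsets.
The extension defined by $t=\psi(u)$ is separable and has the required property.

{\bf Step 2:} We find a rational extension $K_0/k(u)$ over which $Y$ has an adelic point.

By the Lang--Weil estimates and Hensel's lemma, the set $\Sigma$ of places of $k(u)$ at which $Y$ has no local point is finite.
By Step 1, it contains neither $0$ nor $\infty$.
Apply Theorem \ref{thm:intro-poly} to the geometric points of $\Sigma$ and to the integer $n$, and define $K_0=k(s_0)$ by $u=\varphi(s_0)$.
The completion of $K_0$ at a place over $\Sigma$ contains $k_n$, so $Y$ has a point there.
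At the other places, $Y$ inherits a local point from $k(u)$.

{\bf Step 3:} We remove the Brauer--Manin obstruction.

Extend $K_0$ to a tower $(K_i)$ as in Theorem \ref{thm:tower}, inside a separable closure $K^s$ of $K_0$.
The surface $Y^s=Y_{K^s}$ is $\PP^1\times\PP^1$ or a blow-up of $\PP^2$ at rational points \cite{Coo88}.
Thus $\Br(Y^s)=0$, and $M=\Pic(Y^s)$ is free of finite rank.
The images of the groups $\Gal(K^s/K_i)$ in $\Aut(M)$ form a decreasing sequence of finite groups.
Choose $i$ such that they equal a fixed group $G$ from the index $i$ on.
As $M$ is torsion-free, inflation identifies $H^1(K_j,M)$ with $H^1(G,M)$ for all $j\geq i$.

Since $H^3(K_j,\Gm)=0$, the Hochschild--Serre spectral sequence gives exact sequences
\[
\Br(K_j)\longrightarrow\Br(Y_{K_j})\longrightarrow H^1(G,M)\longrightarrow0\qquad(j\geq i),
\]
which are compatible with restriction.
Hence $\Br(Y_{K_j})$ is generated by constant classes and by restrictions of classes $\alpha\in\Br(Y_{K_i})$.
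Moreover, $|G|\cdot\alpha$ is constant for every such $\alpha$.

Choose $j>i$ with $j\geq|G|$, so that $|G|$ divides $[K_j:K_i]$.
Let $P$ be an adelic point of $Y$ over $K_i$, and let $P_j$ be its image over $K_j$.
Constant classes pair trivially with all adelic points, and therefore
\[
\langle\alpha_{K_j},P_j\rangle=[K_j:K_i]\,\langle\alpha,P\rangle=0 .
\]
We may thus take $L=K_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-dP}]
Let $Y$ be the generic fiber and let $L$ be given by Proposition \ref{prop:BM}.
Del Pezzo surfaces of degree at least $5$ over a global field satisfy the Hasse principle \cite[Theorem 2.1]{VA13}.
For del Pezzo surfaces of degree $4$ over a global function field of odd characteristic, Tian proved that the Brauer--Manin obstruction is the only obstruction to the Hasse principle \cite{Tia25}.
In both cases $Y(L)\neq\emptyset$.

A del Pezzo surface of degree at least $3$ with a rational point is unirational over its ground field.
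This is due to Segre, Manin, Koll\'ar and Pieropan, see the introduction of \cite{FvL16}.
Hence $k(X)\subset L(Y)\subset L(y_1,\dots,y_N)$ for some $N$, and the last field is purely transcendental over $k$.
\end{proof}

\begin{remark}
Proposition \ref{prop:BM} holds in every degree and every characteristic.
Consequently, Theorem \ref{thm:intro-dP} would extend to fibrations in cubic surfaces if the Brauer--Manin obstruction were known to be the only obstruction to the Hasse principle for cubic surfaces over $k(t)$.
\end{remark}

\end{document}
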